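\documentclass[a4paper,11pt]{amsart}

\title[Toric charts of braid varieties]{Toric charts of braid varieties and the uniqueness of cluster structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\calclayout

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\seed}{\mathbf{s}}
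\newcommand{\uf}{\mathrm{uf}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\begin{abstract}
Cluster structures on braid varieties are built from families of open algebraic tori. We study all open tori in these varieties. Each one is log-canonical for the standard Poisson structure and determines a chamber of the scattering diagram. In simply-laced type, the open tori are in bijection with the cluster-tilting objects of a $2$-Calabi--Yau category. For any really full rank cluster variety whose quiver is mutation equivalent to an acyclic one, we deduce that every open torus is a cluster torus. The cluster structure is then determined by the variety, and all automorphisms are quasi-cluster up to scalars and orientation. The main step is a positivity theorem for Euler characteristics of moduli of framed modules.
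\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Scientific context}

Cluster structures are now known on Bott--Samelson cells \cite{SW21} and on braid varieties \cite{CGGLSS25,GLSB25}. Each construction starts from an explicit supply of open tori, such as those attached to Demazure weaves, and mutation produces more. We call any open subvariety isomorphic to an algebraic torus a \emph{toric chart}. Do these varieties have toric charts which the constructions miss? If they do not, then the cluster structure is an invariant of the variety.

The same question arises elsewhere. Exact Lagrangian fillings of Legendrian links give toric charts \cite{JT24}, and the expected classification of fillings by seeds \cite{CG24} requires these charts to be cluster tori. Corti \cite{Cor23} asks when the toric charts of a log Calabi--Yau variety are related by mutations. For surfaces there are positive results of Blanc \cite{Bla13} and Hacking--Keating \cite{HK22}. Some hypothesis is needed, since Zhou \cite{Zho20} found two inequivalent cluster structures on the variety of the Markov quiver.

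\subsection{Poisson compatibility and classification}

Cheah \cite{Che26} proved that the weave tori of a braid variety, and more generally its cluster tori, are log-canonical for the standard Poisson structure. We extend this to all toric charts and then classify them.

\begin{thm}\label{thm:main}
Let $U$ be a braid variety, or the complement of the frozen divisors in a Bott--Samelson cell of symmetrisable Kac--Moody type.
\begin{enumerate}[(1)]
\item Every toric chart $S\subset U$ is log-canonical for every Poisson structure compatible with the cluster structure. Every regular function on $U$ which is invertible on $S$ is a scalar multiple of a theta function.
\item If the Cartan matrix is symmetric, the toric charts of $U$ are in bijection with the basic cluster-tilting objects of an associated $2$-Calabi--Yau category. The cluster tori correspond to the reachable objects.
\item If the quiver is mutation equivalent to an acyclic quiver, or if the $g$-vector fan is dense, then every toric chart is a cluster torus.
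\end{enumerate}
\end{thm}

Part (3) holds for all really full rank seeds with an acyclic quiver, including wild ones. In the situation of (3), we show that the cluster structure is unique, describe all automorphisms of $U$, and solve the isomorphism problem up to torus factors.

The \emph{reachability conjecture} predicts that all cluster-tilting objects in (2) are related by mutations, see \cite[\S1]{GLS12}. We do not prove it. Part (2) shows that it is equivalent to a statement about the variety alone, namely that $U$ has no toric charts besides its cluster tori.

\subsection{Walls and stable modules}

A toric chart gives an open cone which meets no wall of the scattering diagram. To obtain a cluster-tilting object, we must show that no module is semistable on this cone. Wall functions record Euler characteristics of moduli spaces of framed modules \cite{Bri17}. These spaces can be singular, so a non-empty one might have Euler characteristic zero and leave no trace in the diagram. Theorem \ref{thm:positivity} shows that this never happens.

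Several ingredients are due to others. The use of the volume form follows Gross--Hacking--Keel \cite{GHK15}, and we rely on the valuative independence theorem of Cheung--Magee--Mandel--Muller \cite{CMMM25}. That a toric chart should give a chamber is suggested by the intrinsic scattering diagrams of Keel--Yu \cite{KY23}. Lemma \ref{lem:BB} is an elementary form of hyperbolic localisation, compare \cite{BBS13,Des22}. Sakamoto \cite{Sak26} recently proved a counterpart of (3) for real simple modules in monoidal categorifications of acyclic cluster algebras.

\subsection{Structure of the paper}

Section \ref{sec:background} collects the facts we need about upper cluster algebras and theta functions. In Section \ref{sec:charts}, we prove Theorem \ref{thm:main}(1) and attach an open cone to each toric chart. Section \ref{sec:walls} proves the positivity theorem. Section \ref{sec:classification} contains the classification, and Section \ref{sec:uniqueness} its consequences.

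\section{Background on cluster algebras}\label{sec:background}

\subsection{Seeds and their varieties}

We work over $\C$. A seed $\seed$ has variables $(A_j)_{j\in J}$, mutable indices $J_\uf\subset J$, and a $J\times J_\uf$ extended exchange matrix $\widetilde E$ with skew-symmetrisable principal part. Put $r=|J|$ and $n=|J_\uf|$. The \emph{exchange ratios} are $y_k=A^{\widetilde Ee_k}$ for $k\in J_\uf$. We write $\cU=\cU(\seed)$ for the upper cluster algebra with all frozen variables inverted, and $U=U(\seed)=\Spec\cU$.

\begin{defn}
A seed has \emph{really full rank} if the rows of $\widetilde E$ span $\Z^n$ over $\Z$. It is \emph{admissible} if in addition it has a green-to-red sequence and $\cU$ is finitely generated.
\end{defn}

The varieties in Theorem \ref{thm:main} are of the form $U(\seed)$ for admissible seeds. For braid varieties, see \cite[Theorem 1.1 and \S8]{CGGLSS25}. For Bott--Samelson cells, the coordinate ring and the green-to-red sequence are given in \cite{SW21}. There the rows indexed by the successors of the mutable positions form a unitriangular submatrix of $\widetilde E$, so the rank condition holds.

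Let $L=\C[A_j^{\pm1}]_{j\in J}$, and let $L_k$ be the Laurent polynomial ring of the seed $\mu_k(\seed)$. The following facts are standard.

\begin{lem}\label{lem:factorial}
Suppose that $\seed$ has really full rank and that $\cU$ is finitely generated.
\begin{enumerate}[(1)]
\item The ring $\cU$ is factorial. The mutable variables $A_k$ are pairwise non-associate primes, and the units are the scalar multiples of Laurent monomials in the frozen variables.
\item The local rings of $\cU$ and of $L_k$ at the prime $A_k$ are equal.
\item The upper cluster algebra of the seed obtained by freezing $k$ is $\cU[A_k^{-1}]$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\cU=L\cap\bigcap_kL_k$ by \cite[Corollary 1.9]{BFZ05}. The columns of $\widetilde E$ are primitive, so $1+y_k$ is irreducible. In $L_k$, the element $A_k$ is associate to $1+y_k$ and is therefore prime. It is a unit in $L$ and in $L_j$ for $j\neq k$. Hence $A_k\cU=\cU\cap A_kL_k$ is a prime ideal containing no other $A_j$. Inverting these primes gives $L$, and (1) follows from Nagata's criterion. The two rings in (2) are discrete valuation rings of the same field, one contained in the other. For (3), localise the finite intersection above and note that $L\subset L_k[A_k^{-1}]$.
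\end{proof}

\subsection{Scattering diagrams and theta functions}\label{sec:theta}

Let $\seed$ be admissible, and let $\fD$ be its scattering diagram in $\R^J$ \cite{GHKK18}. It is the pullback of a diagram in $\R^n$ under the projection $\pi$ which forgets the frozen coordinates. For $v\in\Z^J$, let $\val_v$ be the valuation which sends a Laurent polynomial $\sum c_pA^p$ to $\min\{v\cdot p\mid c_p\neq0\}$. We use the following results.

\begin{enumerate}[(T1)]
\item The theta functions $\vartheta_p$, for $p\in\Z^J$, form a basis of $\cU$. Each is $A^p$ times a polynomial in the $y_k$ with constant term $1$. A cluster monomial is the theta function indexed by its $g$-vector, and the $g$-vector cones of seeds are closures of chambers of $\fD$. See \cite[Theorems 0.3, 2.13 and 4.9]{GHKK18} and \cite[Appendix A]{Qin24}.
\item We may assume that every wall function of $\fD$ is $(1+z^m)^c$, where $c$ is a positive integer and $m\neq0$ is parallel to the wall \cite[Theorem 1.13]{GHKK18}. In particular, all broken lines have positive coefficients.
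\item The coefficient of $\vartheta_u$ in $\vartheta_p\vartheta_q$ is a weighted count of pairs of broken lines. These have initial exponents $p$ and $q$, end at a fixed generic point sufficiently close to $u$, and have final exponents adding up to $u$ \cite[Proposition 6.4]{GHKK18}.
\item For every $v$ and every finite sum, $\val_v\bigl(\sum c_p\vartheta_p\bigr)=\min\{\val_v(\vartheta_p)\mid c_p\neq0\}$ \cite{CMMM25}.
\end{enumerate}

\begin{eg}\label{eg:111}
For the word $(1,1,1)$ in type $A_1$, the variety $U\subset\mathbb{A}^3$ is the complement of the surface $z_1z_2z_3-z_1-z_3=0$. The quiver has type $A_2$. The five mutable variables are
$$z_1,\quad z_1z_2-1,\quad z_2,\quad z_2z_3-1,\quad z_3,$$
and the clusters consist of cyclically consecutive pairs.
\end{eg}

\section{Toric charts and the Poisson structure}\label{sec:charts}

Throughout this section, $\seed$ is admissible and $S\subset U$ is a toric chart.

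\subsection{Toric charts are log-canonical}

A \emph{toric valuation} of a torus is the order of vanishing along a boundary divisor of one of its toric compactifications. For the initial torus $\Spec L$, these are the $\val_v$ with $v$ primitive. A Laurent polynomial on which all toric valuations are non-negative is constant.

\begin{lem}\label{lem:valuations}
Every toric valuation of $S$ is a toric valuation of the initial torus.
\end{lem}
\begin{proof}
Let $\Omega=\bigwedge_{j\in J}d\log A_j$. For a divisorial valuation $\nu$ of $\C(U)$, put $a(\nu)=1+\operatorname{ord}_\nu(\Omega)$. This is the log discrepancy of $\nu$ for a smooth toric compactification of the initial torus with its boundary. Hence $a(\nu)\geq0$, with equality exactly when $\nu$ is a toric valuation of the initial torus, see \cite[\S1]{GHK15}.

Mutation preserves $\Omega$ up to sign. By Lemma \ref{lem:factorial}(2), $\Omega$ is therefore regular at the generic point of each divisor $\{A_k=0\}$. These divisors cover the complement of the initial torus, so $\Omega$ is regular in codimension one. As $S$ is smooth, $\Omega|_S=h\,\Omega_S$, where $h\in\C[S]$ and $\Omega_S$ is an invariant volume form on $S$.

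For a toric valuation $\nu$ of $S$, we get $\nu(h)=a(\nu)\geq0$. So $h$ is a non-zero constant, and $a(\nu)=0$ for all these $\nu$.
\end{proof}

\begin{thm}\label{thm:logcanonical}
Let $\{\cdot,\cdot\}$ be a Poisson bracket compatible with the cluster structure. Then $\{f,g\}/fg$ is constant for all units $f,g$ of $\C[S]$.
\end{thm}
\begin{proof}
The bracket preserves the Laurent polynomial ring of each seed. It therefore preserves $\cU$, and $\{f,g\}/fg\in\C[S]$.

The bracket of two Laurent monomials in the $A_j$ is a scalar multiple of their product. So $\val_v(\{f,g\}/fg)\geq0$ for non-zero $f,g\in L$, and then for all non-zero rational functions by the Leibniz rule. By Lemma \ref{lem:valuations}, all toric valuations of $S$ are non-negative on $\{f,g\}/fg$.
\end{proof}

For braid varieties, this applies to the standard Poisson structure, which is compatible by \cite{Che26}.

\subsection{The cone of a toric chart}

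The chart $S$ is affine and $\cU$ is factorial, so $S=\{f_S\neq0\}$ for some $f_S\in\cU$. Let $\Gamma(S)$ be the monoid of elements of $\cU$ which are invertible on $S$. It generates the group $\C[S]^\times$.

\begin{prop}\label{prop:theta}
Every $f\in\Gamma(S)$ is a scalar multiple of a theta function.
\end{prop}
\begin{proof}
Write $f=\sum c_p\vartheta_p$ and fix $p$ with $c_p\neq0$. By Lemma \ref{lem:valuations} and (T4), we have $\nu(\vartheta_p)\geq\nu(f)$ for every toric valuation $\nu$ of $S$. Since $\vartheta_p/f$ lies in $\C[S]$, it is constant.
\end{proof}

Let $G(S)=\{p\mid\vartheta_p\in\Gamma(S)\}$. Comparing the leading terms in (T1) gives
\begin{equation}\label{eqn:multiplicative}
\vartheta_p\vartheta_q=\vartheta_{p+q}\qquad\text{for }p,q\in G(S).
\end{equation}
So $G(S)$ is a monoid isomorphic to $\Gamma(S)/\C^\times$, and it generates a subgroup of rank $r$ in $\Z^J$.

\begin{defn}
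The \emph{cone of $S$} is the interior $\sigma(S)$ of the convex cone spanned by $G(S)$.
\end{defn}

The cone $\sigma(S)$ is non-empty, and each of its rational points has a positive multiple in $G(S)$. It is stable under translation in the frozen directions, because frozen variables are units.

\begin{thm}\label{thm:cone}
The cone $\sigma(S)$ meets no wall of $\fD$. Distinct toric charts have disjoint cones.
\end{thm}
\begin{proof}
Suppose that a wall $\mathfrak d$ with function $(1+z^m)^c$ meets $\sigma(S)$. Choose a rational point $x\in\sigma(S)$ in the relative interior of $\mathfrak d$. Write $x=p+q$, for rational points $p,q\in\sigma(S)$ lying strictly on opposite sides of the hyperplane spanned by $\mathfrak d$. After multiplying all three by a large integer, we may assume that $p,q\in G(S)$ and that $u=x+m$ is in the relative interior of $\mathfrak d$.

Take a generic point $b$ close to $u$ and on the same side as $q$. The ray from $b$ in the direction $p+m$ crosses the hyperplane near $u$, hence at a point of $\mathfrak d$. There is therefore a broken line with initial exponent $p$ which bends only at this point, and ends at $b$ with exponent $p+m$. Pair it with the straight line of exponent $q$ ending at $b$. By (T2) and (T3), $\vartheta_u$ has a positive coefficient in $\vartheta_p\vartheta_q$. This contradicts \eqref{eqn:multiplicative}, as $u\neq p+q$.

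For the second claim, let $p\in G(S)\cap\sigma(S)$, and let $f_S$ be proportional to $\vartheta_q$. Since $p$ is an interior point, a positive multiple of $Kp-q$ lies in $G(S)$ for large $K$. By \eqref{eqn:multiplicative}, $f_S$ divides a power of $\vartheta_p$, and so $S=\{\vartheta_p\neq0\}$. If $\sigma(S)$ meets $\sigma(S')$, we may choose the same $p$ for both charts.
\end{proof}

\begin{cor}\label{cor:dense}
If the union of the $g$-vector cones is dense in $\R^J$, then every toric chart is a cluster torus.
\end{cor}
\begin{proof}
The open set $\sigma(S)$ meets the interior of the $g$-vector cone of some seed. By (T1), this interior is contained in the cone of the torus of that seed.
\end{proof}

The hypothesis holds in finite and affine type \cite{RS22}, and for marked surfaces other than once-punctured closed ones \cite{Yur20}. In particular, the variety of Example \ref{eg:111} contains exactly five open tori.

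\begin{lem}\label{lem:product}
The toric charts of $U\times\Gm$ are the products $S\times\Gm$, for $S$ a toric chart of $U$.
\end{lem}
\begin{proof}
Adding an isolated frozen variable $t$ gives an admissible seed for $U\times\Gm$, with theta functions $\vartheta_pt^k$. By Proposition \ref{prop:theta}, every toric chart has the form $\{\vartheta_p\neq0\}\times\Gm$. Its ring is $\cU[\vartheta_p^{-1}][t^{\pm1}]$, which has a basis formed by its units modulo scalars. These units are homogeneous in $t$. Taking degree zero shows that $\cU[\vartheta_p^{-1}]$ is a Laurent polynomial ring.
\end{proof}

\section{Walls and semistable modules}\label{sec:walls}

\subsection{The category of a reduced word}\label{sec:category}

Fix a symmetric generalised Cartan matrix and a reduced word $\underline w$ of length $r$. Let $\seed(\underline w)$ be the standard seed of its Bott--Samelson cell, and put $\cU=\cU(\seed(\underline w))$. Let $\cC_w$ be the associated Frobenius category of modules over the preprojective algebra \cite{BIRS09,GLS11}. Its stable category is Hom-finite and $2$-Calabi--Yau. Every basic cluster-tilting module has $r$ indecomposable summands, including all the indecomposable projectives of $\cC_w$, and the quiver of its endomorphism algebra has no loops.

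The seed $\seed(\underline w)$ comes from a cluster-tilting module $V$. A cluster-tilting module is \emph{reachable} if it is obtained from $V$ by mutations. We need the following results.

\begin{enumerate}[(C1)]
\item There are functions $\varphi_X\in\cU$, for $X\in\cC_w$, with $\varphi_{X\oplus Y}=\varphi_X\varphi_Y$. Localising their span at the projectives gives $\cU$, and the clusters are given by the summands of the reachable cluster-tilting modules \cite{GLS11}.
\item If $\Ext^1(X,Y)\neq0$, then $\varphi_X\varphi_Y$ is a linear combination of functions $\varphi_E$. Here $E$ runs over the middle terms of non-split extensions between $X$ and $Y$, in either direction \cite{GLS07}.
\item The function $\varphi_X$ is $A^{\ind X}$ times a polynomial in the $y_k$ with constant term $1$. Here $\ind X=[V_0]-[V_1]$ for an exact sequence $0\to V_1\to V_0\to X\to0$ with $V_i\in\add V$. The shift $V[1]$ is reachable. See \cite[\S1]{GLS12}, whose choice of sign for $\widetilde E$ we adopt.
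\item The stable endomorphism algebra $\Lambda$ of $V$ is the Jacobian algebra of a non-degenerate potential $W$ on the mutable quiver $Q$ \cite[\S6]{BIRSm11}. There is a set $C$ of arrows such that each term of $W$ contains exactly one arrow of $C$, and $Q\setminus C$ is acyclic.
\end{enumerate}

The set $C$ is obtained as follows, see also \cite{ART11}. Orient the Dynkin graph acyclically. The arrows of $Q$ either run along one level, all in the same direction, or join two levels. Let $C$ consist of the arrows between levels which oppose the orientation. Each term of $W$ is the product of one such arrow, one arrow following the orientation, and a path along a level.

Giving $C$ degree one and the other arrows degree zero makes $W$ homogeneous of degree one, and gives every cycle positive degree. In particular, the uncompleted Jacobian algebra is graded with finite-dimensional pieces, and so equals its finite-dimensional completion $\Lambda$.

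For $\theta\in\R^n$, a representation $M$ is \emph{$\theta$-semistable} if $\theta(M)=0$ and $\theta(M')\leq0$ for all $M'\subset M$. For a cluster-tilting module $T$, let $\tau(T)\subset\R^n$ be the open simplicial cone spanned by the vectors $\pi(\ind T_k)$ of its non-projective summands. Thus $\tau(V)$ and $\tau(V[1])$ are the positive and negative orthants.

\begin{enumerate}[(C1),start=5]
\item Remove from $\R^n$ the closure of the set of $\theta$ admitting a non-zero $\theta$-semistable $\Lambda$-module. The connected components of what remains are the cones $\tau(T)$, and they are distinct for distinct basic $T$. This combines \cite[Theorem 3.17]{Asa21} with \cite[Theorem 4.7]{AIR14}.
\item If $\theta$ is in the relative interior of a facet of $\tau(T)$, then the $\theta$-semistable $\Lambda$-modules are the direct sums of copies of one stable module.
\end{enumerate}

For (C6), the semistable modules form the module category of a local algebra \cite[Theorem 3.14]{BST19}. This algebra is a quotient of the endomorphism ring of a summand of $T$ modulo the maps factoring through the other summands. It equals $\C$ because there are no loops.

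\subsection{Framed moduli spaces}

Let $d\in\N^n$ satisfy $\theta(d)=0$. Let $N_d=N_d(\theta)$ be the moduli space of pairs $(M,u)$ such that:
\begin{itemize}
\item $M$ is a $\theta$-semistable representation of $Q$, without relations, of dimension $d$;
\item $u\in\bigoplus_iM_i$, and every proper subrepresentation containing $u$ has $\theta<0$.
\end{itemize}
For fixed $d$, we may replace $\theta$ by a rational vector with the same signs on all $e\leq d$. The variety $N_d$ is smooth, and is projective over the affine variety of semisimple representations \cite{ER09}. The trace of $W$ is a function on $N_d$, also written $W$. Its critical locus $F_d=F_d(\theta)$ consists of the pairs for which $M$ is a $\Lambda$-module. It is projective, since there is only one semisimple $\Lambda$-module of dimension $d$.

\begin{enumerate}[(C1),start=7]
\item The diagram $\fD$, viewed in $\R^n$, is equivalent to the stability scattering diagram of $\Lambda$ \cite[Theorem 1.2.2]{Qin24}, see also \cite{Mou19}. At a general point $\theta$ of a rational hyperplane, the wall-crossing automorphism of the latter multiplies $z^{(1,\dots,1)}$ by $\sum_d\chi(F_d(\theta))\,y^d$ \cite[Theorem 1.1]{Bri17}.
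\end{enumerate}

The goal of this section is the following.

\begin{thm}\label{thm:positivity}
If $F_d(\theta)$ is non-empty, then $\chi(F_d(\theta))>0$.
\end{thm}

We write $[X]\in\Z[v]$ for the virtual Poincar\'e polynomial
$$[X]=\sum_{k,j}(-1)^k\dim\operatorname{gr}_jH^k_c(X)\,v^j,$$
where $\operatorname{gr}$ refers to the weight filtration. It is additive and multiplicative, $[\mathbb A^1]=v^2$, and its value at $v=1$ is $\chi(X)$. If $X$ is non-empty, its leading coefficient is positive.

If $X$ has a $\Gm$-action and a function $W$ of weight one, we put
$$\langle X\rangle=[W^{-1}(0)]-[W^{-1}(1)].$$
All non-zero fibres of $W$ are isomorphic. It follows by stratifying the fibres that $\langle X\times X'\rangle=\langle X\rangle\langle X'\rangle$, where the product carries the function $W+W'$.

Let $\Gm$ act on representations of $Q$ by scaling the arrows in $C$. Every cycle has positive degree, so this action contracts the variety of semisimple representations to a point. Hence every point of $N_d$ has a limit as $t\to0$, and the fixed locus $N_d^{\Gm}$ is projective.

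\begin{lem}\label{lem:BB}
Let $N^\alpha$ be the components of $N_d^{\Gm}$. There are integers $r_\alpha\geq0$ such that
\begin{equation}\label{eqn:BB}
\langle N_d\rangle=\sum_\alpha v^{2r_\alpha}\,[F_d\cap N^\alpha].
\end{equation}
In particular, $\langle N_d\rangle$ has value $\chi(F_d)$ at $v=1$, and it is zero if and only if $F_d$ is empty.
\end{lem}
\begin{proof}
By \cite{BB73}, $N_d$ is the disjoint union of the attracting sets of the $N^\alpha$. Each attracting set is, Zariski locally on $N^\alpha$, equivariantly a product with a representation of $\Gm$ with positive weights. Let $r_\alpha$ be its dimension. Since $W$ has weight one, its restriction to the fibre over $x\in N^\alpha$ is a linear form in the coordinates of weight one.

The differential $dW_x$ vanishes on all weight spaces of $T_xN_d$ except that of weight one. So this linear form is zero exactly when $x\in F_d$. In that case the fibre contributes $v^{2r_\alpha}$ to $\langle N_d\rangle$. Otherwise the levels $0$ and $1$ in the fibre are parallel hyperplanes, and their contributions cancel. This proves \eqref{eqn:BB}.

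At $v=1$, we obtain $\chi(F_d^{\Gm})=\chi(F_d)$. If $F_d$ is non-empty, it has a fixed point. The non-zero terms of \eqref{eqn:BB} have positive leading coefficients, so they cannot cancel.
\end{proof}

\subsection{Evenness and purity}

We now use the reachability of $V[1]$ to show that no odd powers of $v$ occur.

\begin{prop}\label{prop:even}
For all $\theta$ and $d$, the polynomial $\langle N_d(\theta)\rangle$ lies in $\Z[v^2]$.
\end{prop}
\begin{proof}
Let $R_d$ be the affine space of representations of $Q$ of dimension $d$, with base change group $G_d$. Let $(d,e)=\sum_id_ie_i-\sum_{i\to j}d_ie_j$ be the Euler form. We work with formal series over $\Q(v)$ in symbols $t^d$, for $d\in\N^n$, with product
$$t^e\,t^d=v^{-2(d,e)}\,t^{d+e}.$$
Call a series \emph{even} if its coefficients lie in $\Q(v^2)$. Products and inverses of even series are even.

For a class $\mathcal X$ of representations given by constructible, $G_d\times\Gm$-stable subsets $\mathcal X_d\subset R_d$, put
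$$H(\mathcal X)=\sum_d\frac{\langle\mathcal X_d\rangle}{[G_d]}\,t^d.$$
Suppose that $\mathcal Z$ is the class of extensions with a subobject in $\mathcal X$ and a quotient in $\mathcal Y$, and that this subobject is always unique. Then $H(\mathcal Z)=H(\mathcal X)H(\mathcal Y)$. Indeed, the value of $W$ on a block triangular representation is the sum of its values on the diagonal blocks. The off-diagonal blocks of the representation and of the parabolic subgroup together contribute $v^{-2(d,e)}$.

Let $H$ be the series of all representations. The Harder--Narasimhan filtration gives
\begin{equation}\label{eqn:HN}
H=H_>^\theta\,H_0^\theta\,H_<^\theta,
\end{equation}
where $H_0^\theta$ is the series of the $\theta$-semistable representations. The three factors have constant term $1$, and their other terms have $\theta(d)>0$, $\theta(d)=0$ and $\theta(d)<0$ respectively. Such a factorisation is unique and is computed recursively in $|d|=\sum_id_i$. So if $H$ is even, every $H_0^\theta$ is even.

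Write $H_0^\theta=\sum h_dt^d$. If $M$ is semistable and $u\in\bigoplus_iM_i$, there is a unique smallest semistable subrepresentation of $M$ containing $u$. The same count as above gives
\begin{equation}\label{eqn:framed}
\sum_dv^{2|d|}h_d\,t^d=\Bigl(\sum_d\langle N_d(\theta)\rangle\,t^d\Bigr)H_0^\theta.
\end{equation}
This determines $(v^{2|d|}-1)h_d$ from $\langle N_d\rangle$ and terms of lower degree. Hence $H_0^\theta$ is even if and only if all $\langle N_d(\theta)\rangle$ are even. It remains to prove that $H$ is even.

If $\theta$ lies in a cone $\tau(T)$, then $F_d$ is empty for $d\neq0$ by (C5). So $H_0^\theta=1$, by Lemma \ref{lem:BB} and \eqref{eqn:framed}.

Next let $\theta$ be in the relative interior of a facet of $\tau(T)$. Let $M$ be the stable module in (C6), with dimension vector $c$. Then $F_d$ is empty unless $d=kc$, and $F_{kc}$ is the bijective image of the Grassmannian $\Gr(k,M)$ of linear subspaces. Being unique, $M$ is isomorphic to all its rescalings and so admits a grading. The action of $\Gm$ on the Grassmannian comes from this grading, and its fixed components are products of Grassmannians. By \eqref{eqn:BB} and \eqref{eqn:framed}, $H_0^\theta$ is even and is supported on the multiples of $c$.

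Now truncate all series in a fixed degree. For $\theta'$ close to $\theta$, the factorisation \eqref{eqn:HN} at $\theta'$ is obtained from that at $\theta$ by factorising $H_0^\theta$. So $H_<^\theta$ is constant on each cone $\tau(T)$. When we cross a facet at $\theta$, it is multiplied on the left by $(H_0^\theta)^{\pm1}$. Follow a mutation sequence from $V$ to $V[1]$. We start with $H_<^\theta=1$, end with $H_<^\theta=H$, and multiply by an even series at each step. Thus $H$ is even in every degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positivity}]
The variety $N_d$ is smooth and quasi-projective. Its $\Gm$-action has a compact fixed locus and has all limits at $0$. The function $W$ has weight one, and its critical locus is compact. Under these hypotheses, the compactly supported vanishing cycle cohomology of $W$ is pure \cite[Theorem 3.1]{DMSS15}, and its weight polynomial is $\langle N_d\rangle$ \cite[Proposition 2.12 and Theorem B.1]{BBS13}. Here the vanishing cycle sheaf is normalised to be the constant sheaf when $W=0$. Therefore
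$$\langle N_d\rangle=\sum_k(-1)^kb_kv^k\qquad\text{with all }b_k\geq0.$$
Proposition \ref{prop:even} forces $b_k=0$ for odd $k$. By Lemma \ref{lem:BB}, the $b_k$ are not all zero and $\chi(F_d)=\sum_kb_k$.
\end{proof}

\begin{cor}\label{cor:walls}
Let $O\subset\R^n$ be an open set which meets no wall of $\fD$. Then no $\theta\in O$ admits a non-zero $\theta$-semistable $\Lambda$-module.
\end{cor}
\begin{proof}
Otherwise there is a $\theta$-stable module $M$ for some $\theta\in O$, say of dimension $d$. Stability is an open condition in the hyperplane $d^\perp$, so we may take $\theta$ general in $d^\perp$. Any non-zero vector $u$ in $M$ gives a point of $F_d(\theta)$. By Theorem \ref{thm:positivity} and (C7), the wall-crossing automorphism at $\theta$ is non-trivial. So $\theta$ lies on a wall of $\fD$.
\end{proof}

\section{The classification of toric charts}\label{sec:classification}

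\subsection{Reduced words}

We keep the notation of Section \ref{sec:category}, and put $U=\Spec\cU$.

\begin{lem}\label{lem:tiltingchart}
For every basic cluster-tilting module $T$, reachable or not, $S_T=\{\varphi_T\neq0\}$ is a toric chart of $U$.
\end{lem}
\begin{proof}
Let $T_1,\dots,T_r$ be the summands of $T$. We show that every $\varphi_X$ is a Laurent polynomial in the $\varphi_{T_k}$, by induction on $\dim\Ext^1(T,X)$. If this number is zero, then $X\in\add T$.

Otherwise, choose $k$ with $\Ext^1(T_k,X)\neq0$. A non-split extension $0\to X\to E\to T_k\to0$ gives an exact sequence
$$\Hom(T,T_k)\to\Ext^1(T,X)\to\Ext^1(T,E)\to0$$
whose first map is non-zero. So $\dim\Ext^1(T,E)<\dim\Ext^1(T,X)$. For extensions in the other direction, apply $\Hom(-,T)$ and use the symmetry of $\dim\Ext^1$. By (C2) and induction, $\varphi_{T_k}\varphi_X$ is a Laurent polynomial in the $\varphi_{T_j}$, and hence so is $\varphi_X$.

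By (C1), the ring $\cU[\varphi_T^{-1}]$ is generated by the $\varphi_{T_k}^{\pm1}$. It has dimension $r$, so it is a Laurent polynomial ring.
\end{proof}

\begin{thm}\label{thm:reduced}
The map $T\mapsto S_T$ is a bijection from the isomorphism classes of basic cluster-tilting modules in $\cC_w$ to the toric charts of $U$. For a rigid module $R$, the function $\varphi_R$ is invertible on $S_T$ if and only if $R\in\add T$.
\end{thm}
\begin{proof}
Let $S$ be a toric chart. By Theorem \ref{thm:cone} and Corollary \ref{cor:walls}, no non-zero module is semistable at a point of the open convex set $\pi(\sigma(S))$. By (C5), this set is contained in a single cone $\tau(T)$.

On the other hand, Proposition \ref{prop:theta} and (C3) give $\varphi_{T_k}=\vartheta_{\ind T_k}$ for each summand of $T$. Hence $\pi^{-1}(\tau(T))\subset\sigma(S_T)$. Applying the previous paragraph to $S_T$, we find
$$\sigma(S_T)=\pi^{-1}(\tau(T)).$$
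So the charts $S_T$ are distinct. The cone $\sigma(S)$ meets $\sigma(S_T)$, and Theorem \ref{thm:cone} gives $S=S_T$.

If $\varphi_R$ is invertible on $S_T$, then $\pi(\ind R)$ lies in the closure of $\tau(T)$. The indices of the summands of $T$ form a lattice basis, and rigid objects of the stable category are determined by their indices \cite{DK08}. So $R\in\add T$. The converse is clear.
\end{proof}

\subsection{Arbitrary words and braid varieties}

\begin{defn}\label{defn:BStype}
A quiver $Q$ has \emph{Bott--Samelson type} if it is a full subquiver of a quiver mutation equivalent to the mutable quiver of $\seed(\underline w)$, for a reduced word $\underline w$ of symmetric Kac--Moody type.
\end{defn}

Fix such a realisation. There is then a reachable cluster-tilting module $R\oplus T'$, where $R$ contains the projectives and the summands of $T'$ are the vertices of $Q$. Let $\cC_Q$ be the Iyama--Yoshino reduction of the stable category of $\cC_w$ at $R$ \cite{IY08}. It is $2$-Calabi--Yau, and its cluster-tilting objects correspond, compatibly with mutation, to the cluster-tilting modules containing $R$. We call one \emph{reachable} if it is obtained from $T'$ by mutations in $\cC_Q$.

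\begin{lem}\label{lem:examples}
The following quivers have Bott--Samelson type.
\begin{enumerate}[(1)]
\item The mutable quiver of $\seed(\underline w)$, for any word $\underline w$ of symmetric Kac--Moody type.
\item The mutable quiver of any braid variety of simply-laced type.
\item Any acyclic quiver $Q$. In this case $\cC_Q$ can be taken to be its cluster category.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), we use a thickening in the spirit of \cite{BY25}. Add a node $\infty$ with $a_{i\infty}=a_{\infty i}=-2$ for all $i$. No braid move applies to the word $(i_1,\infty,i_2,\infty,\dots,i_\ell)$, so it is reduced. The arrows between two levels depend only on how the letters of those levels interlace. Deleting the level $\infty$ therefore recovers the quiver of $(i_1,\dots,i_\ell)$.

For (2), seeds of braid varieties are obtained from those in (1) by mutation, freezing and deletion. See the proof of \cite[Theorem 5.22]{CGGLSS25}, or \cite{BY25}.

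For (3), the path algebra of $Q$ is the stable endomorphism algebra of a reachable cluster-tilting module in some $\cC_w$ \cite[\S1]{GLS12}. The stable category of $\cC_w$ is then the cluster category of $Q$ by \cite{KR08}.
\end{proof}

\begin{thm}\label{thm:classification}
Let $\seed$ be a seed of really full rank whose mutable quiver $Q$ has Bott--Samelson type. Then $\seed$ is admissible, and the toric charts of $U(\seed)$ are in bijection with the isomorphism classes of basic cluster-tilting objects in $\cC_Q$. The cluster tori correspond to the reachable objects.
\end{thm}
\begin{proof}
Green-to-red sequences persist under mutation and under passing to full subquivers \cite{Mul16}, so $Q$ has one.

Let $\seed_R$ be the seed of $R\oplus T'$ with the summands of $R$ frozen. It has really full rank, and $U(\seed_R)=\{\varphi_R\neq0\}\subset U$ by Lemma \ref{lem:factorial}(3). Its toric charts are the toric charts of $U$ on which $\varphi_R$ is invertible. By Theorem \ref{thm:reduced}, they are the $S_T$ with $R\in\add T$. This proves the theorem for $\seed_R$.

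For a general $\seed$, form the seed with quiver $Q$ which has the frozen rows of both $\seed$ and $\seed_R$. The rows of either extended exchange matrix span $\Z^n$, so they can be used to clear the frozen rows of the other. These row operations multiply variables by frozen monomials and preserve the exchange ratios, see \cite[\S5]{LS22}. We obtain an isomorphism
$$U(\seed)\times\Gm^a\cong U(\seed_R)\times\Gm^b$$
which matches the cluster tori. In particular $\cU(\seed)$ is finitely generated, and Lemma \ref{lem:product} completes the proof.
\end{proof}

\begin{cor}\label{cor:acyclic}
Let $\seed$ be a seed of really full rank whose quiver is mutation equivalent to an acyclic quiver. Then every toric chart of $U(\seed)$ is a cluster torus.
\end{cor}
\begin{proof}
All basic cluster-tilting objects in the cluster category of an acyclic quiver are related by mutations \cite[Proposition 3.5]{BMRRT06}.
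\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is Theorem \ref{thm:logcanonical} and Proposition \ref{prop:theta}. Part (2) is Lemma \ref{lem:examples} and Theorem \ref{thm:classification}. Part (3) is Corollaries \ref{cor:dense} and \ref{cor:acyclic}.
\end{proof}

\begin{eg}
Take the word $(1,2,1,2)$ for the Cartan matrix with $a_{12}=a_{21}=-3$. The mutable quiver has two vertices and three arrows. Its $g$-vector cones miss an open sector, so Corollary \ref{cor:dense} does not apply. By Corollary \ref{cor:acyclic}, the toric charts of this fourfold are nevertheless exactly its cluster tori, which are indexed by $\Z$.
\end{eg}

\begin{rem}
By \cite{Che26}, the seed of a Bott--Samelson chart $\mathcal O^\gamma$ is the seed of the supported subword together with isolated frozen variables. Our results therefore apply to the complement of the frozen divisors in each of these charts.
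\end{rem}

\section{Uniqueness of the cluster structure}\label{sec:uniqueness}

We finish by showing that a seed can be recovered from its torus. The relation in the next theorem is quasi-equivalence in the sense of \cite{Fra16}, up to scalars and reversal of the arrows in components of the quiver.

\begin{thm}\label{thm:uniqueness}
Let $\seed$ be an admissible seed such that every toric chart of $U(\seed)$ is a cluster torus. Let $\seed'$ be any seed of really full rank in the same field with $\cU(\seed')=\cU(\seed)$. Then there are a seed $\mathbf t$ mutation equivalent to $\seed$ and a bijection of mutable indices such that:
\begin{enumerate}[(1)]
\item the frozen variables of $\seed'$ and of $\mathbf t$ generate the same group modulo scalars;
\item corresponding mutable variables differ by scalars and frozen Laurent monomials;
\item corresponding exchange ratios satisfy $y_k'=y_k^{\epsilon_k}$, where the sign $\epsilon_k$ is constant on each connected component of the mutable quiver.
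\end{enumerate}
\end{thm}
\begin{proof}
The torus of $\seed'$ is a toric chart, so it is the torus of some seed $\mathbf t$ mutation equivalent to $\seed$. Apply Lemma \ref{lem:factorial}(1) to both seeds. The frozen variables generate $\cU^\times/\C^\times$, and the mutable variables are equations for the components of the complement of the torus. This gives the bijection, together with (1) and (2).

It follows that the ring $P_k=\C[A_j^{\pm1}]_{j\neq k}$ is the same for both seeds. By Lemma \ref{lem:factorial}(2), the kernel of the map from $P_k$ to the residue field of $\cU$ at $A_k$ is generated by $1+y_k$. For the same reason it is generated by $1+y_k'$. These two binomials are therefore associates in $P_k$, which forces $y_k'=y_k^{\pm1}$.

The principal parts of the exchange matrices now satisfy $\varepsilon'_{jk}=\epsilon_k\varepsilon_{jk}$. Both are skew-symmetrisable, so $\epsilon_j=\epsilon_k$ whenever $\varepsilon_{jk}\neq0$.
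\end{proof}

\begin{cor}\label{cor:automorphisms}
Let $\seed$ be a seed of really full rank. Suppose either that its quiver is mutation equivalent to an acyclic quiver, or that $\seed$ is admissible with a dense $g$-vector fan.
\begin{enumerate}[(1)]
\item Every automorphism of the variety $U(\seed)$ permutes the cluster tori. It is quasi-cluster, up to scalars and reversal of components of the quiver.
\item Let $\seed'$ be any seed of really full rank. Then $U(\seed)\times\Gm^a\cong U(\seed')\times\Gm^b$ for some $a,b$ if and only if the mutable exchange matrices are mutation equivalent, up to relabelling and changing the signs of connected components.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), apply Theorem \ref{thm:uniqueness} to the pullback of $\seed$ under the automorphism. For the forward implication in (2), add isolated frozen variables to both seeds and apply the theorem again. For the converse, note that negating columns of $\widetilde E$ along a component does not change the upper cluster algebra. The row operations in the proof of Theorem \ref{thm:classification} then give the isomorphism.
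\end{proof}

\begin{rem}
Suppose that an exact Lagrangian filling induces a toric chart of a simply-laced braid variety. By Theorem \ref{thm:main}, it determines a cluster-tilting object, whether or not the filling comes from a weave. When the quiver is mutation equivalent to an acyclic one, it determines a seed. For the $ADE$ links, the number of charts which fillings can induce is therefore at most the number of clusters, as predicted in \cite{CG24}. Our methods say nothing about whether two fillings with the same chart are Hamiltonian isotopic.
\end{rem}

\end{document}
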